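\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\mce}{\mathcal E}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mcn}{\mathcal N}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}

\begin{document}
\title[Inverse problems for the Einstein vacuum equations]{Inverse problems for the Einstein vacuum equations without sources}
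\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an inverse problem for the Einstein vacuum equations in which no source term is allowed. On a $4$-dimensional globally hyperbolic space-time, the initial data are perturbed, subject to the constraints, in an arbitrarily small open subset $B$ of a Cauchy surface. One component of the curvature is then recorded along a single time-like geodesic $\mu$. We prove that if $B$ carries no Killing initial data, these measurements determine the space-time up to isometry in $I^+(B)\cap I^-(\mu)$. Nothing is assumed about the topology or about conjugate points, and the condition on $B$ cannot be dropped. Points that no light ray from $B$ can reach are probed by the interaction of nine gravitational waves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The inverse problem}
This paper concerns the recovery of a vacuum space-time from its own gravitational waves. Every metric that enters the measurements is an exact solution of the vacuum equations.

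Let $(M,g)$ be a smooth, connected, time oriented, globally hyperbolic Lorentzian manifold of dimension $1+3$. We call it a vacuum space-time if
\begin{equation}\label{ein}
\Ric(g)=\Lambda g
\end{equation}
for a constant $\Lambda\in\R$. The chronological and causal relations are written $\ll$ and $\le$, and the corresponding futures and pasts are $I^\pm$ and $J^\pm$. Let $\Sigma$ be a smooth space-like Cauchy surface. Its induced metric and second fundamental form $d=(\kappa,K)$ satisfy the constraint equations
\begin{equation}\label{constr}
\Phi(d):=\big(R_\kappa-|K|^2+(\tr K)^2,\ \dv K-\nabla\tr K\big)=(2\Lambda,0).
\end{equation}

An \emph{emitter} is a non-empty, connected, relatively compact open set $B\subset\Sigma$. A \emph{detector} is a future pointing, unit speed time-like geodesic $\mu:[0,T]\to M$ with $\mu(0)\in\Sigma\setminus B$, together with a parallel unit vector field $e$ along $\mu$ orthogonal to $\dot\mu$.

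Fix an integer $m\ge6$, as large as one wishes. We say that initial data $\tilde d$ are \emph{admissible} if they solve \eqref{constr} and $\tilde d-d$ belongs to $H^m\times H^{m-1}$ and has compact support in $B$. Let $\tilde g$ be the vacuum development of $\tilde d$. The data are unchanged near $\mu(0)$, so the initial values of $\mu,\dot\mu,e$ define a detector $(\tilde\mu,\tilde e)$ for $\tilde g$. By Cauchy stability it exists on $[0,T]$ when $\tilde d$ is close to $d$. We define the \emph{data-to-signal map} by
\begin{equation}\label{defL}
L(\tilde d|_B)(t)=\Riem_{\tilde g}\big(\dot{\tilde\mu}(t),\tilde e(t),\dot{\tilde\mu}(t),\tilde e(t)\big),\qquad 0\le t\le T.
\end{equation}
Each experiment thus returns one real function of time, namely the tidal acceleration of two neighboring test masses along the line joining them. The inverse problem is to determine $(M,g)$ from $d|_B$ and $L$. Neither the position of the detector nor the metric near it is given.

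The perturbation is confined to $J^+(B)$, and the detector is influenced only by $J^-(\mu(T))$. Up to its boundary, the largest set that the waves can probe is therefore
\[
D=I^+(B)\cap I^-(\mu(T)).
\]
If $B$ is a punctured ball about $\mu(0)$, however small, then $D$ contains the diamond $I^+(\mu(0))\cap I^-(\mu(T))$.

\subsection{Determination of the metric}
Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the nonlinear interaction of waves can be used to recover a Lorentzian manifold. They treated a scalar equation with a quadratic term. Lassas, Uhlmann and Wang \cite{LUW} treated general semilinear terms and recovered the conformal factor in many cases; see also \cite{CLZ}. For scalar equations, Feizmohammadi, Lassas and Oksanen \cite{FLO} separated the sources from the receivers, and Nursultanov, Oksanen and Tzou \cite{NOT} reduced the receiver to one curve.

These equations serve as models for the Einstein equations. Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} determined the conformal class, and the metric in vacuum regions, for gravity coupled to at least four scalar fields with independent differentials near the observer. Vacuum space-times were determined in \cite{LUW1} by driving the Einstein--Maxwell system with electric currents. Uhlmann and Wang \cite{UW} determined the metric for general matter sources under a microlocal linearization stability condition. In these three works, matter fields are coupled to gravity and external sources act throughout a neighborhood of the observer's world line. The metric is measured in the whole of that neighborhood.

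Here we solve the problem for \eqref{ein} itself. The only hypothesis concerns the known data on $B$.

\begin{definition}
\textbf{Killing initial data} (KIDs) on an open subset of $\Sigma$ are pairs $(N,X)$, consisting of a function and a vector field, that are annihilated by the formal adjoint of the linearization $\Phi'$ of $\Phi$ at $d$. We say that the set has no KIDs if the only such pair is zero.
\end{definition}

KIDs correspond to Killing fields of the Cauchy development \cite{Mo}. Their absence is a generic property \cite{BCS}. We can now state the main result.

\begin{theorem}\label{main}
Let $(M_j,g_j)$, $j=1,2$, be $4$-dimensional globally hyperbolic vacuum space-times with Cauchy surfaces $\Sigma_j$, initial data $d_j$, emitters $B_j$ and detectors $(\mu_j,e_j)$ defined on $[0,T]$. Suppose that a diffeomorphism identifies $(B_1,d_1|_{B_1})$ with $(B_2,d_2|_{B_2})$. Denote both by $(B,d)$, and assume that $B$ has no KIDs. If
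\[
L_1(\tilde d)=L_2(\tilde d)
\]
for all admissible $\tilde d$ in a neighborhood of $d$ in $H^m\times H^{m-1}$, then there is a diffeomorphism
\[
\Psi: I^+(B_1)\cap I^-(\mu_1(T))\longrightarrow I^+(B_2)\cap I^-(\mu_2(T))
\]
such that $\Psi^*g_2=g_1$. It preserves the time orientation, and $\Psi(\mu_1(t))=\mu_2(t)$ whenever $\mu_1(t)$ is in its domain.
\end{theorem}

The manifolds need not be diffeomorphic, their Cauchy surfaces may be compact or not, and light rays may form arbitrary caustics. The emitter may be arbitrarily small and $T$ arbitrarily large. The theorem asserts uniqueness only; we prove no stability estimate.

The absence of sources changes the geometry of the problem. When sources act along a world line, each point of the diamond can be reached by a light ray from the source region. The light rays from $B$, by contrast, may fill only a thin shell along the past boundary of $D$. The waves that probe the rest of $D$ have to be created by the nonlinearity, at places where the metric is itself unknown.

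We do not use unique continuation across time-like surfaces, which fails for general wave operators with smooth coefficients \cite{AB}. For inverse problems for linear wave equations with time-dependent coefficients, we refer to the uniqueness results in \cite{AFO,ORS} and the counterexamples in \cite{OS}.

\subsection{An example where the metric cannot be determined}
Theorem \ref{main} is false without the assumption on KIDs. Let $M_1$ be Minkowski space and $M_2=\R\times\mathbb T^3$ a flat product. In both, let $B$ be a small Euclidean ball in $\{t=0\}$ and let the detector be at rest.

Admissible data on $B$, extended by the flat data to $\R^3$, have zero ADM energy. By the rigidity part of the positive mass theorem \cite{SY}, they are induced by a hypersurface in Minkowski space. Hence all the perturbed space-times are flat, and $L_1=L_2=0$. For large $T$, however, the set $D$ contains a closed geodesic in $M_2$ and does not in $M_1$.

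\subsection{Outline of the paper}
We use multiple-fold linearization, as in \cite{KLU,LUW}, and interactions of three waves, as in \cite{CLOP,FLO}. Three nearly parallel gravitational beams can generate a fourth one with any direction and any linear polarization. We use this to turn a neighborhood of an achronal light ray from $B$ into an artificial source region. Achronality prevents the beams from refocusing, which lets us exclude all unwanted interactions. If the required ray does not exist, then the beams from $B$ illuminate a whole Cauchy surface, and uniqueness for the Cauchy problem finishes the proof. The creation of waves inside the light cone is related to the self-spreading of singularities found by Beals \cite{Bea}.

Section \ref{prel} contains the geometric preliminaries, the construction of beams, and the treatment of the constraints. In Section \ref{inter} we compute the interaction of three beams and the signal it produces. In Section \ref{direct} we determine the metric at the points reached directly from $B$. Section \ref{high} treats the interaction of nine waves, and Theorem \ref{main} is proved in Section \ref{pf}.

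\section{Einstein equations on Lorentzian manifolds}\label{prel}
\subsection{Lorentzian geometry}
The signature is $(-,+,+,+)$, and we identify vectors and covectors using $g$. For a future pointing light-like vector $a$ at a point $x_a$, let $\gamma_a(s)$, $s\ge0$, be the future inextendible geodesic with initial velocity $a$. We also write $\gamma_a$ for its image. Its cut parameter is
\[
\rho(a)=\sup\{s:\gamma_a(s)\notin I^+(x_a)\}.
\]
We use the following standard properties of globally hyperbolic manifolds; see \cite[Chapters 3, 9, 10]{BEE}, \cite{O} and \cite[Section 2]{KLU}.

\begin{enumerate}
\item[(G1)] The relation $\le$ is closed, and $J^+(\Sigma)\cap J^-(y)$ is compact. If a causal curve from $x$ to $y$ is not an unbroken light-like pregeodesic, then $x\ll y$.
\item[(G2)] The function $\rho$ is positive and lower semicontinuous. The segment $\gamma_a([0,\rho(a)))$ has no pair of conjugate points and meets any other light-like geodesic at most once. If a light-like segment from $z$ to $q$ is achronal and $x$ is an interior point of it, then $q$ comes strictly before the cut point of $x$.
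\item[(G3)] Along a light-like geodesic, the points conjugate to a given point are isolated. Two distinct light-like geodesics have finitely many common points in a compact set. If $a_i\to a$, any limit of points of $\gamma_{a_i}$ belongs to $\gamma_a$.
\end{enumerate}

\begin{lemma}\label{avoid}
Let $x\in M$ and let $\Gamma$ be a finite union of smooth curves. For almost every light-like direction at $x$, the geodesic through $x$ in this direction meets $\Gamma$ only at $x$ or at points conjugate to $x$.
\end{lemma}
\begin{proof}
In the open subset of $T_xM\setminus0$ where $\exp_x$ is non-singular, the preimage of $\Gamma$ is covered by countably many smooth curves. The light-like vectors on these curves determine a set of measure zero in the $2$-sphere of light-like directions.
\end{proof}

Set $W=I^+(\Sigma)\cap I^-(\mu(T))$. The \emph{arrival time} of $q\in W$ is
\[
\tau(q)=\min\{t: q\le\mu(t)\}\in(0,T).
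\]
The function $\tau$ is continuous, because $q\ll\mu(t)$ for $t>\tau(q)$ and $q\notin J^-(\mu(t))$ for $t<\tau(q)$, and both conditions are open. It is non-decreasing along future pointing causal curves. Since $\mu(\tau(q))\notin I^+(q)$, property (G1) gives:
\begin{equation}\label{mono}
\text{$\tau$ is strictly increasing along $\gamma_a\cap W$ if $\gamma_a$ does not meet $\mu$.}
\end{equation}

We shall also use that two local isometries of a connected manifold agree if they agree to first order at one point.

\subsection{The reduced equations and the asymptotic expansion}
For $\tilde g=g+u$, let $Z^i=\tilde g^{jk}(\tilde\Gamma^i_{jk}-\Gamma^i_{jk})$. The reduced Einstein equations are
\begin{equation}\label{red}
2\Ric(\tilde g)-2\Lambda\tilde g-\mathcal L_Z\tilde g=0.
\end{equation}
The left side is the sum of $-\tilde g^{jk}\nabla_j\nabla_ku$, terms quadratic in $\nabla u$, and terms without derivatives of $u$. Its linearization is $-P$, where $P$ is $\nabla^j\nabla_j$ plus an operator of order zero. The linearization of $Z$ is $\delta u=\dv\bar u$, where $\bar u=u-\frac12(\tr u)g$. The Bianchi identity gives
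\begin{equation}\label{bianchi}
\delta Pu=(\nabla^j\nabla_j+\Lambda)\delta u.
\end{equation}

We recall the local theory from \cite{Cb}. Let $\nu$ be the unit normal of $\Sigma$, and let the Cauchy data $\bu=(u,\nabla_\nu u)|_\Sigma$ be small in $H^m\times H^{m-1}$ and compactly supported in $B$. Then \eqref{red} has a unique solution near $J^+(\Sigma)\cap J^-(\mu(T))$. Let $\mce(\bu)\in C([0,T])$ be the right side of \eqref{defL}, computed with this solution. If the induced data $\tilde d(\bu)$ satisfy the constraints and $Z|_\Sigma=0$, then $\tilde g$ solves \eqref{ein}, and $\mce(\bu)=L(\tilde d(\bu))$.

By energy estimates, $\mce$ is of class $C^9$ near zero when $m$ is large. Increasing $m$ only weakens the hypothesis of Theorem \ref{main}, so we assume that this is the case.

Let $I$ be a set with at most nine elements, and take $\bu=\sum_{i\in I}\eps_i\bw_i$ with $\bw_i$ smooth. For non-empty $S\subset I$, denote by $u_S$ and $\mce_S$ the result of applying $\prod_{i\in S}\p_{\eps_i}$ at $\eps=0$ to $u$ and $\mce(\bu)$. These are multilinear in the $\bw_i$, so we may allow complex $\bw_i$. The field $u_i$ solves $Pu_i=0$ with data $\bw_i$. For $|S|\ge2$, the field $u_S$ has zero Cauchy data and
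\begin{equation}\label{hier}
Pu_S=f_S:=\sum Q_r(u_{S_1},\dots,u_{S_r}).
\end{equation}
The sum runs over the partitions of $S$ into $r\ge2$ blocks. Each $Q_r$ is a symmetric multilinear differential operator containing at most two derivatives in total. At a point $z$, its terms with two derivatives are the same as for the constant metric $g(z)$ and $\Lambda=0$.

\subsection{Gaussian beams and the causal inverse}
We fix $0<t_1<T$ and work in
\[
\mco=J^+(\Sigma)\cap I^-(\mu(t_1)).
\]
Our fields depend on a small parameter $h>0$. A field is \emph{tempered} if on each compact set each derivative is bounded by some power of $h^{-1}$. It is \emph{negligible} if all its derivatives are locally $O(h^\infty)$. It is \emph{carried by} a closed set if it is tempered and is negligible outside that set. By energy estimates, a solution of $Pu=f$ is tempered, or negligible, in $\mco$ whenever $f$ and the Cauchy data are.

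Consider fields which locally, up to negligible errors, have the form
\begin{equation}\label{wkb}
h^\omega e^{i\phi/h}A,\qquad A\sim A_0+hA_1+\cdots,
\end{equation}
with smooth $\phi$ and $A_k$. Distances refer to an auxiliary Riemannian metric.
\begin{itemize}
\item A \emph{packet} at $(z,\xi)\in T^*M\setminus0$ is a field carried by $\{z\}$ that has the form \eqref{wkb} near $z$, with $\phi(z)=0$, $d\phi(z)=\xi$ and $\im\phi\ge c\dist(\cdot,z)^2$ for some $c>0$.
\item Let $\gamma$ be a light-like geodesic, and let the covector field $\xi$ be a non-zero constant real multiple of $\dot\gamma$. A \emph{beam} along $(\gamma,\xi)$ is a field carried by $\gamma$ that has the form \eqref{wkb} near each point of $\gamma$, with $\phi=0$ and $d\phi=\xi$ on $\gamma$ and $\im\phi\ge c\dist(\cdot,\gamma)^2$.
\end{itemize}
We call $\omega$ the order. The value of $A_0$ at $z$, or on $\gamma$, is the principal symbol.

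For a real unit space-like covector $n$ orthogonal to $\xi$, put
\[
E(n)=2n\otimes n-g.
\]
We say that a beam or a packet is \emph{polarized along} $n$ if its principal symbol is
\begin{equation}\label{pol}
cE(n)+\xi\odot X,\qquad c\in\mathbb C\setminus0,
\end{equation}
for some complex covector $X$, where $\xi\odot X=\frac12(\xi\otimes X+X\otimes\xi)$. For a beam, $n$ is understood to be parallel along $\gamma$. Adding a multiple of $\xi$ to $n$ does not change this notion. Every tensor $A_0$ of the form \eqref{pol}, with $\xi$ light-like, satisfies $\bar A_0(\xi,\cdot)=0$.

\begin{lemma}\label{beam}
Let $\xi\neq0$ be a light-like covector at $x\in B$, and let $n$ be a unit covector orthogonal to $\xi$. There are Cauchy data $\bw$, supported in any given neighborhood of $x$, with the following properties. The solution of $Pw=0$ is a beam with initial covector $\xi$, it is polarized along $n$, and $\delta w$ is negligible. The data can be chosen to depend only on the metric near $x$.
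\end{lemma}
\begin{proof}
We use the classical construction of Gaussian beams \cite{Ra}. The phase solves the eikonal equation and the $A_k$ solve the transport equations, all to infinite order on $\gamma$. The restrictions $A_k|_\Sigma$ are free. On $\gamma$, the tensor $A_0$ is a non-vanishing multiple of the parallel transport of $A_0(x)$.

The amplitude of $h\,\delta(e^{i\phi/h}A)$ has coefficients $i\bar A_k(\nabla\phi,\cdot)+\delta A_{k-1}$. Near $x$, the map $A\mapsto\bar A(\nabla\phi,\cdot)$ is surjective. We can therefore choose the $A_k|_\Sigma$ recursively, with $A_0(x)=E(n)$, so that these coefficients vanish on $\Sigma$ near $x$. By \eqref{bianchi} they satisfy the transport equations of $\nabla^j\nabla_j+\Lambda$, so they vanish to infinite order on $\gamma$. Cut off the amplitude near $\gamma$, and let $\bw$ be the Cauchy data of the resulting field. The exact solution differs from that field by a negligible one.
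\end{proof}

\begin{lemma}\label{inv}
Let $f$ be a packet of order $\omega$ at $(z,\xi)$, where $z\in\mco\setminus\Sigma$, and let $Pu=f$ with zero Cauchy data.
\begin{enumerate}
\item If $\xi$ is not light-like, then $u$ is a packet of order $\omega+2$ with the same phase. Its principal symbol is that of $f$ divided by $-g(\xi,\xi)$.
\item If $\xi$ is light-like, then $u$ is carried by the future half-geodesic $\gamma$ from $z$ tangent to $\xi$. Away from $z$ it is a beam, with covector the parallel transport of $\xi$. If $f$ is polarized along $n$, so is $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), the function $g(d\phi,d\phi)$ does not vanish near $z$, and the amplitudes are found by repeated division.

In case (2), choose the sign so that $\dot\gamma(0)=\pm2\xi$ is future pointing, and choose $s_1$ with $\gamma(s_1)\notin\overline\mco$. The Gaussian beam construction for the operator $ih\p_s\pm h^2P$ gives packets $f_s=h^\omega e^{i\varphi(s,x)/h}A(s,x)$ centered at $\gamma(s)$, for $0\le s\le s_1$, such that
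\[
(ih\p_s\pm h^2P)f_s=O(h^\infty),\qquad f_0=f+O(h^\infty).
\]
The principal symbol of $f_s$ is a non-zero multiple of the parallel transport of that of $f$. The field
\[
v=\mp ih\int_0^{s_1}f_s\,ds
\]
has negligible Cauchy data and satisfies $Pv=f-f_{s_1}+O(h^\infty)$. Thus $u-v$ is negligible in $\mco$, and $u$ is carried by $\gamma$.

Let $0<s_0<s_1$. At $(s_0,\gamma(s_0))$ we have $\p_s\varphi=\mp g(\xi,\xi)=0$ and $\im\p_s^2\varphi>0$. Apply complex stationary phase in $s$, with $x$ as a parameter; see \cite[Theorem 7.7.12]{Ho} and \cite[Section 2]{MS}. Near $\gamma(s_0)$ this puts $v$ in the form \eqref{wkb}, with order $\omega+\frac32$ and with principal symbol a non-zero multiple of that of $f_{s_0}$. On $\gamma$, the new phase vanishes and its differential is the transport of $\xi$. Its imaginary part is at least $c\inf_s\im\varphi(s,x)\ge c'\dist(x,\gamma)^2$.
\end{proof}

\subsection{The constraint equations}
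Corvino and Schoen \cite{CS} and Chru\'sciel and Delay \cite{CD} showed that data without KIDs admit compactly supported deformations. We need a version with smooth dependence on parameters, and we include a proof.

Let $\Omega\Subset B$ be a connected domain with smooth boundary. The map
\[
\mcc(\bu)=\big(\Phi(\tilde d(\bu))-\Phi(d),\ Z|_\Sigma\big)
\]
is a nonlinear differential operator on $\Sigma$. Near zero it is smooth from $H^m_0(\Omega)\times H^{m-1}_0(\Omega)$ to $H^{m-2}_0(\Omega)\times H_0^{m-1}(\Omega)$.

\begin{lemma}\label{onto}
If $B$ has no KIDs, then each compact subset of $B$ is contained in a domain $\Omega$ for which $\mcc'(0)$ is surjective.
\end{lemma}
\begin{proof}
For $Y=(N,X)$, the two components of $\Phi'^*Y$ are
\[
\nabla^2N-(\Delta N)\kappa+D_1Y,\qquad -\tfrac12\mathcal L_X\kappa+(\dv X)\kappa+D_0Y,
\]
where $D_i$ is a differential operator of order $i$ on $\Sigma$. By taking traces we can solve for $\nabla^2N$ and $\mathcal L_X\kappa$. Moreover, $\nabla^2X$ is a linear combination of components of $\nabla\mathcal L_X\kappa$ and $X$. Hence $\nabla^2Y$ is a linear expression in $Y$, $\nabla Y$, $\Phi'^*Y$, and the first derivatives of the second component of $\Phi'^*Y$.

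It follows that KIDs are smooth and that on a connected set they are determined by their $1$-jet at one point. Exhaust $B$ by connected smooth domains. The corresponding spaces of $1$-jets of KIDs decrease and are finite dimensional, so they stabilize. They stabilize at zero, since $B$ has no KIDs. We can thus choose $\Omega$ without KIDs.

The Ne\v cas inequality states that $\|Y\|_{k}\le C(\|\nabla Y\|_{k-1}+\|Y\|_{k-1})$ for the norms of $H^k(\Omega)$ and every integer $k$; see \cite{AG}. Applying it twice gives
\[
\|Y\|_{2-m}\le C\big(\|\Phi'^*Y\|_{H^{-m}(\Omega)\times H^{1-m}(\Omega)}+\|Y\|_{1-m}\big).
\]
The last term can be dropped, by Rellich's theorem and the injectivity of $\Phi'^*$. By duality, $\Phi'$ maps $H_0^m\times H_0^{m-1}$ onto $H_0^{m-2}$.

Every variation of $d$ is induced by some $\bu$. The four components of $\nabla_\nu u(\nu,\cdot)$ do not affect this variation, and they enter $\delta u|_\Sigma$ through an invertible matrix. So $\delta u|_\Sigma$ can be prescribed as well.
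\end{proof}

Suppose now that the hypotheses of Theorem \ref{main} hold. The two cosmological constants agree by \eqref{constr}. By local uniqueness for the Cauchy problem, the identification of the emitters extends to a time orientation preserving isometry between neighborhoods of $B$ in $M_1$ and $M_2$. We identify these neighborhoods. The map $\mcc$ and the data in Lemma \ref{beam} are then the same for both space-times.

\begin{prop}\label{equal}
Under the hypotheses of Theorem \ref{main}, let $\bw_i$, $i\in I$, be data given by Lemma \ref{beam}, with pairwise disjoint supports. Then the signals $\mce_I^{1}$ and $\mce_I^{2}$ in the two space-times differ by a negligible function.
\end{prop}
\begin{proof}
Choose $\Omega$ as in Lemma \ref{onto} containing the supports, and let $R$ be a bounded right inverse of $\mcc'(0)$. The implicit function theorem gives a smooth map $\Theta(\bw)=\bw+Rz(\bw)$, defined for all small $\bw$, with $z(0)=0$ and $\mcc\circ\Theta=0$. By hypothesis,
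\begin{equation}\label{theta}
\mce^1\circ\Theta=\mce^2\circ\Theta\quad\text{near zero.}
\end{equation}

Let $\Theta_S$ and $z_S$ be the derivatives at zero in the directions $\bw_i$, $i\in S$, extended complex multilinearly. Since $Pw_i=0$ and $\delta w_i$ is negligible, $w_i$ solves the linearized Einstein equations up to a negligible error. Hence $z_i=-\mcc'(0)\bw_i=O(h^\infty)$. For $|S|\ge2$ we have
\[
z_S=-\sum\mcc^{(r)}(0)(\Theta_{S_1},\dots,\Theta_{S_r}),
\]
summed over partitions with $r\ge2$. The term $\mcc^{(|S|)}(0)\big((\bw_i)_{i\in S}\big)$ vanishes, because $\mcc$ is local and the supports are disjoint. By induction, $\Theta_i=\bw_i+O(h^\infty)$ and $\Theta_S=O(h^\infty)$ for $|S|\ge2$, in $H^m\times H^{m-1}$.

Differentiating \eqref{theta} now gives $\mce^1_I-\mce_I^2=O(h^\infty)$ in $C([0,T])$. This difference is tempered, so by interpolation all its derivatives are $O(h^\infty)$.
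\end{proof}

\section{Analysis of the nonlinear interactions}\label{inter}
\subsection{Assumptions and notation}\label{assump}
Let $\gamma_1,\gamma_2,\gamma_3$ be future light-like half-geodesics starting in $J^+(\Sigma)$, none of which contains the initial point of another. Suppose that in $\mco$ the field $u_i$ is carried by $\gamma_i$, and that away from the initial point it is a beam of order $\omega_i$ with covector $\xi_i$.

For $S\subset\{1,2,3\}$ with $|S|\ge2$, suppose that $u_S$ has zero Cauchy data and satisfies \eqref{hier} up to a negligible error. We do not require $Pu_i=0$; this freedom is needed in Section \ref{high}. At a common point of the geodesics concerned, we write $\xi_S=\sum_{i\in S}\xi_i$.

\subsection{Two waves interacting}
\begin{lemma}\label{two}
In $\mco$, the field $u_{ij}$ is a sum of packets of order $\omega_i+\omega_j$ at the points of $\gamma_i\cap\gamma_j$. The source $f_{123}$ is a sum of packets of order $\omega_1+\omega_2+\omega_3-2$ at the points of $\gamma_1\cap\gamma_2\cap\gamma_3$. In particular, $u_{123}$ is negligible if there is no such point in $\mco$.
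\end{lemma}
\begin{proof}
At a common point $z$ of $\gamma_i$ and $\gamma_j$ the tangents are independent, so $\im(\phi_i+\phi_j)\ge c\dist(\cdot,z)^2$. Thus $f_{ij}$ is a packet of order $\omega_i+\omega_j-2$ near $z$. The sum of two non-proportional light-like covectors is neither zero nor light-like, and Lemma \ref{inv}(1) applies.

Each term of $f_{123}$ is therefore carried by the triple intersection and has phase $\phi_1+\phi_2+\phi_3$ there. Its covector $\xi_{123}$ is non-zero, because $\xi_{12}$ is not light-like.
\end{proof}

\subsection{Three waves interacting}
Three pairwise non-proportional light-like covectors form a basis of a Lorentzian $3$-plane. Any fourth light-like direction in this plane has three non-zero coefficients in that basis. The following computation gives a special case of the graviton scattering amplitude \cite{DeW}. We obtain it from the reduction of the vacuum equations by a space-like symmetry; compare \cite{Mo2}.

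\begin{prop}\label{three}
Suppose that $\gamma_1\cap\gamma_2\cap\gamma_3\cap\mco=\{z\}$ and that $\xi=\xi_{123}$ is light-like. Then $u_{123}$ is carried by the future half-geodesic from $z$ tangent to $\xi$, and away from $z$ it is a beam with covector $\xi$. Let $n$ be a unit normal to the span of $\xi_1,\xi_2,\xi_3$. If $u_1,u_2,u_3$ are polarized along $n$ at $z$, then $u_{123}$ is polarized along $n$.
\end{prop}
\begin{proof}
By Lemmas \ref{two} and \ref{inv}, we only have to show that the principal symbol $F$ of $f_{123}$ has the form \eqref{pol}. We write $\equiv$ for equality modulo tensors $\xi\odot X$.

\textbf{Step 1:} Put $\eta=g(z)$. On $T_zM$ we consider formal metrics
\begin{equation}\label{formal}
G=\eta+\sum_{\emptyset\neq S\subset\{1,2,3\}}\eps^SA_Se^{i\xi_S\cdot x},\qquad \eps^S=\prod_{i\in S}\eps_i,\quad \eps_i^2=0,
\end{equation}
with constant tensors $A_S$. If $\Ric(G)=\eps_1\eps_2\eps_3\,r\,e^{i\xi\cdot x}$, we call $r$ the \emph{obstruction} of $G$.

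Take $A_S$ to be the principal symbol of $u_S$ at $z$ for $|S|\le2$, and take $A_{123}=0$. Only terms with two derivatives contribute to the principal symbols in \eqref{hier}. Hence
\[
2\Ric(G)-\mathcal L_ZG=\eps_1\eps_2\eps_3\,Fe^{i\xi\cdot x},
\]
where $Z$ is defined relative to $\eta$. The coefficients $Z_i$ vanish because $\bar A_i(\xi_i,\cdot)=0$. The Bianchi identity at order $\eps_i\eps_j$ gives $\eta(\xi_{ij},\xi_{ij})Z_{ij}=0$, so $Z_{ij}=0$. Therefore $G$ has an obstruction $r$, and $F\equiv2r$.

\textbf{Step 2:} We claim that the class of the obstruction depends only on the classes of the $A_i$ modulo tensors $\xi_i\odot X$.

A formal change of variables $x\mapsto x+\eps^SXe^{i\xi_S\cdot x}$ preserves the form \eqref{formal} and the obstruction. It adds $2i\,\xi_S\odot X$ to $A_S$, and otherwise changes only coefficients indexed by larger sets. Given two metrics with obstructions and with equivalent $A_i$, we may therefore arrange that their $A_i$ agree.

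The linearized Ricci tensor of $Ae^{i\zeta\cdot x}$ has coefficient
\begin{equation}\label{linric}
\tfrac12\eta(\zeta,\zeta)A-\zeta\odot\bar A(\zeta,\cdot).
\end{equation}
This vanishes for the difference of the two tensors $A_{ij}$, with $\zeta=\xi_{ij}$. As $\xi_{ij}$ is not light-like, the difference has the form $\xi_{ij}\odot X$ and can be removed. The metrics now differ only in $A_{123}$. By \eqref{linric} with $\zeta=\xi$, their obstructions are equivalent.

\textbf{Step 3:} By rescaling the $\eps_i$, we may assume that $c=2$ in \eqref{pol} for each of the three waves. Write $\eta=\eta'+n\otimes n$ with $n=dx^3$, so that $E(n)=n\otimes n-\eta'$. The exponentials in \eqref{formal} are independent of $x^3$. For a metric $G'$ and a function $\psi$ of the other three variables, the metric
\[
G=e^{-2\psi}G'+e^{2\psi}n\otimes n
\]
has Ricci tensor
\begin{equation}\label{kk}
\Ric(G)=\Ric(G')-2\,d\psi\otimes d\psi+(\square_{G'}\psi)\,(G'-e^{4\psi}n\otimes n).
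\end{equation}
This follows from the formulas for a warped product and a conformal change.

For $\{i,j,k\}=\{1,2,3\}$, let $s_k=\eta(\xi_i,\xi_j)$. These numbers are real and non-zero. Take
\[
\psi=\sum_i\eps_ie^{i\xi_i\cdot x},\qquad
G'=\eta'+\sum_{i<j}\eps_i\eps_jH_{ij}e^{i\xi_{ij}\cdot x},\qquad
H_{ij}=-\frac{4}{s_k}\,\xi_i\odot\xi_j .
\]
Then $G$ has the form \eqref{formal} with $A_i=2E(n)$.

We have $H_{ij}(\xi_{ij},\cdot)=-2\xi_{ij}$ and $\tr H_{ij}=-4$, so the linear coordinates are harmonic for $G'$. The coefficient of $\eps_i\eps_je^{i\xi_{ij}\cdot x}$ in $\Ric(G')$ is thus $s_kH_{ij}=-4\xi_i\odot\xi_j$, which is also its coefficient in $2\,d\psi\otimes d\psi$. Neither tensor has a cubic term, so the first two terms on the right of \eqref{kk} cancel. Finally,
\[
\square_{G'}\psi=\eps_1\eps_2\eps_3\,e^{i\xi\cdot x}\sum_{i<j}H_{ij}(\xi_k,\xi_k)
=-4\,\eps_1\eps_2\eps_3\,e^{i\xi\cdot x}\sum_{i<j}\frac{s_is_j}{s_k}.
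\]
Together with Steps 1 and 2, this gives
\[
F\equiv 8\,\frac{s_1^2s_2^2+s_2^2s_3^2+s_3^2s_1^2}{s_1s_2s_3}\,E(n),
\]
and the coefficient is not zero.
\end{proof}

\subsection{The signal at the detector}
We return to a general index set $I$ and tempered data $\bw_i$. The detector may have been displaced by waves that crossed it earlier. The next lemma shows that this can neither hide nor imitate a beam.

\begin{lemma}\label{detect}
Let $0<t_0<t_1$, and suppose that $u_S$ is negligible near $y=\mu(t_0)$ for every proper subset $S\subset I$.
\begin{enumerate}
\item If $u_I$ is negligible near $y$, there is $N$ such that $\p_t^k\mce_I(t_0)=O(h^{-N})$ for all $k$.
\item Suppose that near $y$ the field $u_I$ is a beam through $y$ of order $\omega$, with covector $\zeta$, polarized along $n$. Suppose also that at $y$
\begin{equation}\label{visible}
E(n)(v,v)\ne0,\qquad\text{where } v=\zeta(\dot\mu)e-\zeta(e)\dot\mu.
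\end{equation}
Then for each large $k$ there is $c_k>0$ such that $|\p_t^k\mce_I(t_0)|\ge c_kh^{\omega-2-k}$ for small $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a function of $t$ \emph{slow} if near $t_0$ all its derivatives are $O(h^{-N})$ with one and the same $N$. Sums and products of slow functions are slow.

In coordinates, $Y=(\tilde\mu,\dot{\tilde\mu},\tilde e)$ solves the equations of geodesic motion and parallel transport. Its $\eps$-derivatives $Y_S$ solve linear differential equations with tempered right sides, so they are tempered. Near $t_0$ these equations read
\[
\dot Y_S=C(t)Y_S+r_S+(D_1u_S)(\mu(t))+\text{negligible terms}.
\]
Here $C$ is independent of $h$, the operator $D_1$ has order one, and $r_S$ is a polynomial in the $Y_{S'}$, $S'\subsetneq S$, with smooth coefficients independent of $h$. By induction on $S$ and repeated differentiation, $Y_S$ is slow for $S\ne I$. In case (1), $Y_I$ is slow as well. In case (2), $\p_t^kY_I=O(h^{-N}+h^{\omega-k})$ with $N$ independent of $k$.

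In the same way, near $t_0$ the signal $\mce_I$ is the sum of a slow function, a linear function of $Y_I$, and $\Riem'(u_I)(\dot\mu,e,\dot\mu,e)$. This proves (1). In case (2), let $A_0$ be the principal symbol of $u_I$ at $y$. The formula for the linearized curvature gives
\[
\p_t^k\mce_I(t_0)=\pm\tfrac12h^{\omega-2-k}\Big(\big(i\zeta(\dot\mu)\big)^kA_0(v,v)+O(h)\Big)+O(h^{-N}),
\]
where the sign depends on the curvature convention. We have $\zeta(\dot\mu)\ne0$. Since $\zeta(v)=0$, the number $A_0(v,v)$ is a non-zero multiple of $E(n)(v,v)$.
\end{proof}

Condition \eqref{visible} has a simple meaning. Unless $\zeta$ lies in the plane spanned by $\dot\mu$ and $e$, the vector $v$ is non-zero in the Euclidean plane $\zeta^\perp/\R\zeta$. If $\theta$ is the angle between $v$ and $n$ in this plane, then
\begin{equation}\label{angle}
E(n)(v,v)=g(v,v)\cos2\theta.
\end{equation}

\section{Solution to the inverse problem in the directly illuminated region}\label{direct}
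From now on we assume the hypotheses of Theorem \ref{main}. We write $W_j,\tau_j,\mco_j$ for the objects associated with $M_j$.

\subsection{Source rays}
A \emph{source set} is either $B$, or an open set $U\subset W_1$ identified with an open subset of $W_2$ by a time orientation preserving isometry. A \emph{ray} is a future pointing light-like vector $a$ at a point $x_a$ of the source set. It determines half-geodesics $\gamma_a^1\subset M_1$ and $\gamma_a^2\subset M_2$.

We call $a$ \emph{regular} if $\gamma_a^j$ does not meet $\mu_j$, for $j=1,2$. Two rays are \emph{separated} if, in both manifolds, neither half-geodesic contains the initial point of the other. Both conditions are open, by (G3).

We shall often \emph{vary} a ray $a$ at a point $q=\gamma_a^j(s)$, $s>0$. To do so, fix a small space-like hypersurface through $x_a$ in the source set. Take a point near $q$ and a light-like direction near $\dot\gamma_a^j(s)$, and follow the geodesic back to the hypersurface. This procedure has two properties.
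\begin{enumerate}
\item[(V1)] One ray through $q$, or two rays through $q$, can be made regular by an arbitrarily small variation of $q$ and of the directions. Indeed, the procedure defines a submersion into the $5$-dimensional manifold of light-like directions based on the hypersurface. The directions whose geodesics meet $\mu_1$ or $\mu_2$ lie in smooth images of $3$-manifolds.
\item[(V2)] If $q$ is not conjugate to $x_a$, varying only the direction moves the initial point injectively over a surface. Distinct rays obtained in this way are separated, since nearby points of a space-like hypersurface are causally unrelated. Also, the initial point can be moved off any given curves. Hence two rays through $q$ with this non-conjugacy property can be made separated by varying their directions.
\end{enumerate}

\begin{definition}
A source set has the \textbf{crossing property} if the following holds for all regular separated rays $a,b$. The curves $\gamma^1_a,\gamma^1_b$ meet in $W_1$ if and only if $\gamma^2_a,\gamma^2_b$ meet in $W_2$. In that case, their first common points $q_1$ and $q_2$ satisfy $\tau_1(q_1)=\tau_2(q_2)$.
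\end{definition}

\subsection{Detection of crossings}
\begin{lemma}\label{config}
Suppose that a source set does not have the crossing property. After possibly exchanging $M_1$ and $M_2$, there are regular, pairwise separated rays $a,b,c$, times $0<t_0<t_1<T$, and a point $q$ with the following properties, where $\mco_j$ is defined using $t_1$.
\begin{enumerate}
\item $\gamma_a^1\cap\gamma_b^1\cap\gamma^1_c\cap\mco_1=\{q\}$, while $\gamma_a^2\cap\gamma_b^2\cap\mco_2=\emptyset$.
\item There are non-zero covectors $\zeta_a,\zeta_b,\zeta_c$ at $q$, tangent to the three geodesics, whose sum $\zeta$ is light-like. The future geodesic from $q$ tangent to $\zeta$ passes through $\mu_1(t_0)\neq q$.
\item Let $n$ be a unit normal to the span of these covectors. The parallel transports of $\zeta$ and $n$ to $\mu_1(t_0)$ satisfy \eqref{visible}.
\end{enumerate}
\end{lemma}
\begin{proof}
After the exchange, we have regular separated rays $a,b$ whose first common point in $M_1$ is some $q\in W_1$, and such that
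\begin{equation}\label{fail}
\gamma_a^2\cap\gamma_b^2\cap J^-\big(\mu_2(\tau_1(q))\big)=\emptyset.
\end{equation}
These properties persist under small variations of $q$ and the two directions. For \eqref{fail}, this follows from compactness and (G3). Earlier common points in $M_1$ could accumulate only at $q$. This is impossible, because distinct geodesic segments in a convex neighborhood meet at most once.

By (G3), we may therefore assume that $q$ is not conjugate to $x_a$. The light-like geodesics through points of $\mu_1$ in the directions $\dot\mu_1\pm e_1$ cover a set of measure zero, and we may assume that $q$ is outside it.

Now fix $q$ and put $t_0=\tau_1(q)$. By regularity $q\ne\mu_1(t_0)$, so a light-like geodesic joins $q$ to $\mu_1(t_0)$. Let $\zeta$ be its tangent at $q$. By regularity again, $\zeta$ is tangent to neither $\gamma_a^1$ nor $\gamma_b^1$. These three directions span a $3$-plane $\Pi$, with unit normal $n$. As the direction of $b$ varies, $n$ runs over an arc of the unit circle in $\zeta^\perp/\R\zeta$. By \eqref{angle}, we can choose $b$ so that (3) holds.

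Obtain $c$ from $a$ by a small non-zero variation of the direction within $\Pi$. By openness and (V2), the rays $a,b,c$ are regular and pairwise separated. Expanding $\zeta$ in their tangents gives (2).

By \eqref{mono}, the point $q$ is the only common point of $\gamma_a^1$ and $\gamma_b^1$ in $J^-(\mu_1(t_0))$. In view of (G3) and \eqref{fail}, property (1) holds if $t_1$ is close enough to $t_0$.
\end{proof}

\begin{prop}\label{crossB}
The source set $B$ has the crossing property.
\end{prop}
\begin{proof}
Suppose not, and take the configuration in Lemma \ref{config}. Transport $\zeta_a,\zeta_b,\zeta_c$ and $n$ back to the three distinct initial points in $B$. Lemma \ref{beam} gives data $\bw_1,\bw_2,\bw_3$ with disjoint supports and with these covectors and polarizations.

The rays are regular. By Lemma \ref{two}, all $u_S$ with $|S|\le2$ are therefore negligible near $\mu_j(t_0)$ in both manifolds. In $M_2$, the field $u_{123}$ is negligible by the same lemma, so Lemma \ref{detect}(1) applies. In $M_1$, Proposition \ref{three} shows that Lemma \ref{detect}(2) applies. For large $k$, the two estimates contradict Proposition \ref{equal}.
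\end{proof}

\subsection{Determination of the metric from crossings}
Call a pair $(a,s)$ \emph{direct} if $a$ is a ray, $0<s<\rho(a)$ in $M_1$, and $\gamma_a^1(s)\in W_1$. This is an open condition, and it is preserved when $s>0$ is decreased. The points $\gamma_a^1(s)$ given by direct pairs form an open set $V\subset W_1$.

\begin{prop}\label{geom}
If the source set has the crossing property, then
\begin{equation}\label{defPsi}
\Psi(\gamma_a^1(s))=\gamma_a^2(s),\qquad (a,s)\text{ direct},
\end{equation}
defines a time orientation preserving isometry of $V$ onto an open subset of $W_2$. It satisfies $\tau_2\circ\Psi=\tau_1$, and $\Psi(\mu_1(t))=\mu_2(t)$ whenever $\mu_1(t)\in V$.
\end{prop}
\begin{proof}
\textbf{Step 1:} Let $(a,s)$ be direct with $a$ regular, and let $q$ be near $\gamma_a^1(s)$. Consider the rays through $q$ obtained by small variations of $a$. They are regular and pairwise separated. By (G2), the point $q$ is the first common point of any two of them in $M_1$.

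By \eqref{mono}, each of the corresponding geodesics in $M_2$ has at most one point with arrival time $\tau_1(q)$. The crossing property shows that such a point exists and is the same for all these rays. Denote it by $\psi(q)$. The map $\psi$ is continuous, by \eqref{mono} and the continuity of $\tau_1$ and $\tau_2$.

Choose two of these rays depending smoothly on $q$. Their geodesics in $M_2$ cross at $\psi(q)$ with independent tangents. Applying the implicit function theorem to two suitable coordinates, we see that $\psi$ is smooth.

The map $\psi$ takes pieces of $\gamma_b^1$ into $\gamma_b^2$ for all $b$ near $a$. Thus $\psi^*g_2$ vanishes on an open part of each light cone of $g_1$. Since the light cone is an irreducible quadric, $\psi^*g_2=\lambda g_1$ for a smooth function $\lambda$.

\textbf{Step 2:} The local maps of Step 1 fit together along $\gamma_a^1((0,s])$. Near the initial part of this segment, $\psi$ is the given identification, because short rays cross in the same way in both manifolds. So $\lambda=1$ there.

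We now argue as in \cite{KLU}. Where $\lambda>0$, put $\sigma=\lambda^{-1/2}$. The tensor
\[
\Ric(\sigma^{-2}g_1)-\Ric(g_1)-2\sigma^{-1}\nabla^2\sigma
\]
is a multiple of $g_1$. Both metrics satisfy \eqref{ein}, so $\sigma$ is an affine function along light-like geodesics. By continuity, $\lambda=1$ on all of $\gamma_a^1((0,s])$. The same holds for nearby rays. Hence $\psi$ is a local isometry, it preserves affine parameters, and
\begin{equation}\label{affine}
\psi(\gamma_a^1(s))=\gamma_a^2(s),\qquad \tau_2(\gamma_a^2(s))=\tau_1(\gamma_a^1(s)).
\end{equation}

Now let $(a,s)$ be any direct pair, and approximate it by regular ones. By \eqref{affine}, the approximating segments in $M_2$ stay in the compact set $J^+(\Sigma_2)\cap J^-(\mu_2(t))$ for some $t<T$. An inextendible causal geodesic leaves this set. It follows that $\gamma_a^2(s)$ is defined and lies in $W_2$, and that the second identity in \eqref{affine} remains true.

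\textbf{Step 3:} Let $(a,s)$ and $(b,r)$ be direct with $\gamma_a^1(s)=\gamma_b^1(r)=q$. We claim that $\gamma_a^2(s)=\gamma_b^2(r)$. By continuity, (V1) and (V2), we may assume that $a,b$ are regular and separated. Then $q$ is their first common point, by (G2). So $\gamma_a^2$ and $\gamma_b^2$ have a common point with arrival time $\tau_1(q)$. By \eqref{mono} and \eqref{affine}, this point is both $\gamma_a^2(s)$ and $\gamma_b^2(r)$.

Thus $\Psi$ is well defined. It is smooth, since locally $(a,s)$ can be chosen smoothly in terms of $q$. By Step 2, $\Psi^*g_2=g_1$ on a dense set, and hence everywhere. By \eqref{defPsi}, it preserves the time orientation.

\textbf{Step 4:} Suppose that $\Psi$ is not injective. Then there are direct pairs with $\gamma_a^2(s)=\gamma_b^2(r)=q'$ and $\gamma_a^1(s)\ne\gamma_b^1(r)$. This persists under small variations at $q'$. The two segments ending at $q'$ have no conjugate points, because $\Psi$ is a local isometry along them.

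By (V1), (V2) and Lemma \ref{avoid}, we may assume that $a,b$ are regular and separated, and that $\gamma_b^2([0,r))$ misses $\gamma_a^2$. Then $q'$ is their first common point in $M_2$. Therefore $\gamma_a^1$ and $\gamma_b^1$ have a common point with arrival time $\tau_2(q')$. By \eqref{mono}, it equals both $\gamma_a^1(s)$ and $\gamma_b^1(r)$, a contradiction.

Finally, let $q=\mu_1(t)\in V$. Then $\tau_2(\Psi(q))=t$, so $\Psi(q)\le\mu_2(t)$. If these two points were different, we could pull back the initial part of a causal curve between them. This would give points of $J^+(q)\setminus\{q\}$ with $\tau_1\le t$. Such points lie in $J^-(q)$, contrary to causality.
\end{proof}

\section{Higher order interactions}\label{high}
\subsection{An artificial source set}
Let $\Psi_0:V_0\to W_2$ be the map given by Propositions \ref{crossB} and \ref{geom} for the source set $B$. Applying these propositions to short rays, in both orders of the manifolds, shows that
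\begin{equation}\label{Bplus}
B':=B\cap I^-(\mu_1(T))=B\cap I^-(\mu_2(T)).
\end{equation}

We call a ray $\beta$ from $B'$ \emph{escaping} if $\gamma_\beta^1(s)\notin J^-(\mu_1(T))$ for some $s<\rho(\beta)$. Escaping rays form an open set, by (G2). Let
\[
U=\bigcup_{\beta\text{ escaping}}\gamma_\beta^1\cap W_1 .
\]
This is an open subset of $V_0$. We make it a source set by identifying it with $\Psi_0(U)$.

\begin{lemma}\label{esc}
For $j=1,2$ and every escaping ray $\beta$, the set $\gamma_\beta^j\cap W_j$ is contained in $U$. These two segments correspond under $\Psi_0$, together with their parameters. In $W_j\cup B$, an escaping geodesic has no pair of conjugate points, and two distinct escaping geodesics meet at most once.
\end{lemma}
\begin{proof}
Write $\gamma_\beta^1\cap W_1=\gamma_\beta^1((0,s_*))$. As $s\to s_*$, we have $\tau_1(\gamma^1_\beta(s))\to T$, since otherwise the endpoint would lie in $W_1$. Hence $\tau_2(\gamma_\beta^2(s))\to T$, and $\gamma_\beta^2(s)\notin W_2$ for $s\ge s_*$. This proves the first two assertions. The remaining ones hold in $M_1$ by (G2), and the isometry $\Psi_0$ carries them to $M_2$.
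\end{proof}

\subsection{Nine waves interacting}
\begin{prop}\label{crossU}
The source set $U$ has the crossing property.
\end{prop}
\begin{proof}
Suppose not, and take the configuration in Lemma \ref{config}. We shall use only the openness of the set of escaping rays and Lemma \ref{esc}. These are symmetric in $M_1$ and $M_2$, so the possible exchange of the manifolds is harmless.

\textbf{Step 1:} We choose three escaping geodesics through each of $x_a,x_b,x_c$, one triple after another. Consider $x_a$; the other two points are treated in the same way.

Let $\xi_a$ and $n_a$ be the parallel transports of $\zeta_a$ and $n$ from $q$ back to $x_a$. Let $\Gamma_j\subset M_j$ be the union of $\gamma_a^j,\gamma_b^j,\gamma_c^j$, the curve $\mu_j$, and the escaping geodesics already chosen. The directions of escaping geodesics through $x_a$ form a non-empty open set. Call such a direction \emph{good} if, for $j=1,2$, its geodesic meets $\Gamma_j$ within $W_j\cup B$ only at $x_a$. By Lemmas \ref{avoid} and \ref{esc}, almost every direction in this open set is good.

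The $3$-planes
\[
\Pi_\theta=(n_a+\theta\xi_a)^\perp,\qquad\theta\in\R,
\]
all contain $\xi_a$. Their light-like directions form circles, which smoothly foliate the sphere of light-like directions with the direction of $\xi_a$ removed. By Fubini's theorem, some $\Pi_\theta$ contains three good directions different from that of $\xi_a$. We choose these and write
\[
\xi_a=\xi_{a,1}+\xi_{a,2}+\xi_{a,3},
\]
with non-zero covectors in the three directions.

At each stage, $x_a$ lies on no curve of $\Gamma_j$ except $\gamma_a^j$. This follows from separation, regularity and the earlier choices. Consequently, in $W_j\cup B$ and for $j=1,2$:
\begin{enumerate}
\item[(i)] the geodesics of the triple through $x_a$ meet each other and $\gamma_a^j$ only at $x_a$;
\item[(ii)] they do not meet $\gamma_b^j$, $\gamma_c^j$, $\mu_j$, or the geodesics of the other triples.
\end{enumerate}
The same holds with $a,b,c$ permuted. In particular, the nine initial points in $B$ are distinct.

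\textbf{Step 2:} Transport each $\xi_{a,i}$, together with $n_a+\theta\xi_a$, back to $B$ along its escaping geodesic. Do the same for $b$ and $c$. Lemma \ref{beam} gives nine sets of Cauchy data with disjoint supports. We index them by $I=I_a\cup I_b\cup I_c$, according to their triples.

The point $x_a$ belongs to $\mco_j$ for both $j$, since $\tau_2(x_a)=\tau_1(x_a)\le t_0$. By (i) and Proposition \ref{three}, in each manifold the field $u_{I_a}$ is carried by $\gamma_a^j$. Away from $x_a$, it is a beam with covector $\xi_a$, polarized along $n_a$. For $S\subsetneq I_a$, the field $u_S$ is carried by the escaping geodesics of this triple. The same statements hold for $b$ and $c$.

\textbf{Step 3:} Call a subset of $I$ \emph{allowed} if it is contained in one triple or is a union of triples. We claim that the following hold in $\mco_j$, for $j=1,2$.
\begin{itemize}
\item If $S$ is not allowed, then $u_S$ is negligible.
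\item If $S$ is a union of two or three triples, only partitions into unions of triples give non-negligible terms in \eqref{hier}.
\end{itemize}

We use induction on $|S|$. Note that once the claim is known for $I_a\cup I_b$, Lemma \ref{two} shows that $u_{I_a\cup I_b}$ is carried by $\gamma_a^j\cap\gamma_b^j$, and likewise for the other two unions.

Consider a non-negligible term of $f_S$. By induction, all its blocks are allowed. Suppose that one block is a proper subset of a triple, say of $I_a$. Its field is carried by the escaping geodesics through $x_a$. Any other block not contained in $I_a$ is then contained in $I_b\cup I_c$. Its field is carried by $\gamma_b^j$, $\gamma_c^j$ and the other two triples of geodesics. By (ii), the product would be negligible. Hence $S\subset I_a$. If no block is a proper subset of a triple, all blocks are unions of triples, and so is $S$. This proves the claim.

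\textbf{Step 4:} By Step 3, the fields $u_{I_a},u_{I_b},u_{I_c}$ satisfy the assumptions of Section \ref{assump} in place of $u_1,u_2,u_3$, with $u_I$ in place of $u_{123}$. Moreover, for $S\ne I$ the field $u_S$ is carried by geodesics that do not pass through $\mu_j(t_0)$.

In $M_2$, Lemma \ref{config}(1) and Lemma \ref{two} show that $u_I$ is negligible. In $M_1$, the three beams have covectors $\zeta_a,\zeta_b,\zeta_c$ at $q$ and are polarized along $n$. By Proposition \ref{three}, $u_I$ is a beam through $\mu_1(t_0)$, and it satisfies \eqref{visible}. The two parts of Lemma \ref{detect} again contradict Proposition \ref{equal}.
\end{proof}

\section{Proof of the main result}\label{pf}
\begin{proof}[Proof of Theorem \ref{main}]
Let $D_j=I^+(B)\cap W_j$. By \eqref{Bplus}, this is the union of the sets $I^+(x)\cap W_j$ over $x\in B'$. Each of these sets is connected: its points are joined to $x$ by time-like curves within it, and it is connected near $x$. We distinguish two cases, according to the geometry of $M_1$.

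\textbf{Case 1:} \emph{For every $x\in B'$, the set $\p J^+(x)$ is not contained in $J^-(\mu_1(T))$.}

Every point of $\p J^+(x)\setminus\{x\}$ is joined to $x$ by an achronal light-like segment, and $J^-(\mu_1(T))$ is closed. So an escaping ray starts at each $x\in B'$.

Let $q\in I^+(x)\cap W_j$, and let $\beta$ be an escaping ray from $x$. Let $z$ be the last point of $\gamma_\beta^j$ in $J^-(q)$. Then $z\notin I^-(q)$, so $z\ne x$. Thus $z\in W_j$, and $z\in U$ by Lemma \ref{esc}.

If $z\neq q$, an achronal light-like segment joins $z$ to $q$. Start a ray on this segment, in $U$ and slightly after $z$. By (G2), it reaches $q$ strictly before its cut point. If $z=q$, a short ray in the open set $U$ does the same.

Propositions \ref{crossU} and \ref{geom}, applied in both orders of the manifolds, now give isometric embeddings
\[
\Psi:D_1\to W_2,\qquad \Psi':D_2\to W_1 .
\]
Near the initial part of $\gamma_\beta$, both agree with the identification of the neighborhoods of $B$. They are isometries, so they agree with it on a whole one-sided neighborhood of $x$.

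Hence time-like curves from $x$ are mapped to time-like curves from $x$, and $\Psi,\Psi'$ map the sets $I^+(x)\cap W_j$ into each other. On these connected sets, both compositions are local isometries that equal the identity near $x$. They are therefore the identity. So $\Psi$ is an isometry of $D_1$ onto $D_2$, and its other properties are given by Proposition \ref{geom}.

\textbf{Case 2:} \emph{There is $x\in B'$ with $\p J^+(x)\subset J^-(\mu_1(T))$.}

Then $\p J^+(x)$ is a compact achronal topological hypersurface. Use a splitting $M_1\cong\R\times\Sigma_1$ with time-like lines and Cauchy level sets \cite{BS}. As in the proof of Penrose's singularity theorem \cite{O}, the projection of $\p J^+(x)$ to $\Sigma_1$ is injective and has open and closed image. So $\Sigma_1$ is compact and $\p J^+(x)$ is a graph over it. In particular, every inextendible time-like curve meets $\p J^+(x)$. It follows that $B'=B$.

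Consider the open set
\[
\mcn=\{q\in D_1: B\not\subset J^-(q)\}.
\]
It is causally convex, being the intersection of a future set with past sets. It contains all points of $I^+(\Sigma_1)$ sufficiently close to any given point of $B$.

Every inextendible time-like curve meets $\mcn$. If the curve passes through $x$, it does so just after $x$. Otherwise it meets $\p J^+(x)\setminus\{x\}$, which is contained in $I^+(B)$. Just before that it lies in $D_1\setminus J^+(x)\subset\mcn$. In particular, $\mcn$ contains an arc of $\mu_1$, since $\mu_1(0)\notin J^+(x)$ and $\mu_1(T)\in I^+(x)$.

The set $\mcn$ is globally hyperbolic, so it has a smooth space-like Cauchy surface $\Sigma'$ by \cite{BS}. By the preceding paragraph and causal convexity, $\Sigma'$ is a Cauchy surface of $M_1$. Hence $\Sigma'$ is compact and connected, and $\mcn$ is connected.

Next we show that $\mcn\subset V_0$. Given $q\in\mcn$, take a path in $B$ from a point of $I^-(q)$ to a point outside $J^-(q)$. Push it slightly into $I^-(\Sigma_1)$, so that its endpoints keep these properties and its causal future meets $\Sigma_1$ only inside $B$. The new path contains a point $z\in\p J^-(q)$. The achronal light-like segment from $z$ to $q$ crosses $B$ at an interior point, so $q\in V_0$ by (G2).

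Thus $\Psi_0(\Sigma')$ is a compact, connected, embedded space-like hypersurface of $M_2$. Such a hypersurface is a Cauchy surface \cite{BILY}. Indeed, in a splitting of $M_2$ its projection to $\Sigma_2$ is a finite covering. The sheets are ordered by time, so there is only one. The hypersurface is therefore a space-like graph over a compact manifold, and every inextendible time-like curve crosses it exactly once.

We have shown that $M_1$ and $M_2$ are globally hyperbolic vacuum developments of the same initial data on $\Sigma'$. By the theorem of Choquet-Bruhat and Geroch \cite{CG}, there are time orientation preserving isometric embeddings $\iota_j:M_j\to\widehat M$ into a common development, with $\iota_1=\iota_2\circ\Psi_0$ on $\Sigma'$. These two maps agree to first order on $\Sigma'$, and hence on all of $\mcn$. By continuity, $\iota_1=\iota_2$ on $B$. By Proposition \ref{geom}, the geodesics $\iota_1\circ\mu_1$ and $\iota_2\circ\mu_2$ agree on an interval, and hence on $[0,T]$.

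An inextendible time-like curve of $\widehat M$ meets $\iota_j(M_j)$ in a connected set, because each component of the intersection must cross $\iota_1(\Sigma')$. So the chronological relation of $M_j$ is the restriction of that of $\widehat M$, and
\[
\iota_1(D_1)=I^+(\iota_1(B))\cap I^-\big(\iota_1(\mu_1(T))\big)=\iota_2(D_2).
\]
The map $\Psi=\iota_2^{-1}\circ\iota_1|_{D_1}$ has all the required properties.
\end{proof}

\end{document}
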